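\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\Oh}{\widehat{O}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zcal}{\mathcal{Z}}
\newcommand{\Acal}{\mathcal{A}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Fcal}{\mathcal{F}}
\newcommand{\Kcal}{\mathcal{K}}
\newcommand{\Rcal}{\mathcal{R}}
\newcommand{\Wcal}{\mathcal{W}}
\newcommand{\cl}[1]{\langle #1\rangle}

\title{Edge-Fault-Tolerant Connectivity Labeling Schemes\\with Nearly Logarithmic Label Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An \emph{edge-fault-tolerant connectivity labeling scheme} labels the vertices and edges of an undirected graph $G$ so that the labels of two vertices $s,t$ and of a set $F$ of failed edges reveal whether $G-F$ has an $s$-$t$ path. When $|F|$ is unrestricted, the shortest known labels, randomized or not, have $O(\log^2 n)$ bits (Long, Pettie, and Saranurak \cite{LPS26}), while the lower bound is $\Omega(\log n)$.

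We close this gap up to lower-order factors. Every $n$-vertex graph has labels of $\log n\cdot(\log\log n)^{O(1)}$ bits that answer \emph{all} queries correctly, for \emph{any} number of faults. A query takes $\poly(|F|,\log n)$ time, and a randomized polynomial-time algorithm finds such labels with high probability.

The main new tool is a family of random walks, only $(\log\log n)^{O(1)}$ per edge, that exposes a surviving edge in every cut that has one, provided that the cuts of a much sparser graph can be recognized.
\end{abstract}

\section{Introduction}

In an \emph{edge-fault-tolerant (EFT) connectivity labeling scheme}, a preprocessing algorithm reads an undirected graph $G=(V,E)$ with $n$ vertices and gives every vertex and edge a bit string, its \emph{label}. A query $\langle s,t,F\rangle$ consists of two vertices and a set of at most $f$ edges. The query algorithm sees the labels of these elements and nothing else, and it must decide whether $s$ and $t$ lie in the same component of $G-F$. The goal is to minimize the \emph{label size}, the length of the longest label. Different vertices of a path need different labels, so $\Omega(\log n)$ bits are necessary already for $f=1$.

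\paragraph{Randomized Labeling Schemes.} Dory and Parter \cite{DP21} began the study of this problem in general graphs, with labels of $O(\min\{f+\log n,\log^3 n\})$ bits. The second term was later reduced to $O(\log^2 n\log f)$ \cite{LPS25}. These schemes answer any one fixed query correctly with high probability. They meet the lower bound only when $f=O(\log n)$.

\paragraph{Fully Correct Labeling Schemes.} A labeling is \emph{fully correct} if it errs on no query. The size of such labels went from $O(f\log n)$ \cite{DP21} and, with deterministic preprocessing, $\widetilde O(f^2)$ \cite{IEWM23}, to $\widetilde O(\sqrt f)$ \cite{LPS25}. Long, Pettie, and Saranurak \cite{LPS26} then removed the dependence on $f$. They compute a cycle basis in which each edge lies on $O(\log n)$ cycles, whose existence is due to Knauer \cite{Kna26}, and let each edge list the identifiers of its cycles. The resulting $O(\log^2 n)$ bits are the best known bound for unrestricted $f$, even among randomized schemes. Sparser bases do not exist in general, as cubic graphs of logarithmic girth show (see \cite{Kna26}). This leaves the following question.

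\begin{center}
\textit{Does tolerating an arbitrary number of edge faults require about $\log^2 n$ bits per label,}\\
\textit{or are about $\log n$ bits enough?}
\end{center}

\paragraph{Our Results.} We show that $\log n\cdot(\log\log n)^{O(1)}$ bits are enough, with full correctness and for any number of faults (Theorem~\ref{thm:main}). This determines the optimal label size up to a $(\log\log n)^{O(1)}$ factor, for every $f$ and under both notions of correctness. We have not tried to optimize the exponent. Unlike that of \cite{LPS26}, our polynomial-time preprocessing is randomized. Derandomizing it, and reaching exactly $O(\log n)$ bits, remain open.

As in \cite{DP21,LPS26}, the task is to decide which subsets of $F$ are cuts. A subset of $F$ determines a candidate side $S$ through a spanning tree, and the difficulty is to notice the \emph{hidden} edges, which leave $S$ but have not failed. We do this with a family of walks of polylogarithmic length. A walk \emph{exposes} a hidden edge if it gets from one side of $S$ to the other without using a failed edge. One walk serves many edges at once, and it need not be closed, so the girth of $G$ is no obstacle. An energy estimate and the local lemma show that $(\log\log n)^{O(1)}$ walks per edge handle all $S$ and $F$ simultaneously. This reduces the problem to a graph that is smaller by a polylogarithmic factor (Section~\ref{sec:walks}). That slack lets us simulate vertices of high degree, and then spread the labels of \cite{LPS26} over many disjoint paths (Section~\ref{sec:local}). Both steps need small sets to expand, which we arrange by a recursive decomposition (Section~\ref{sec:scheme}).

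Several ingredients are borrowed. Contracting well-linked clusters of small boundary, building crossbars, and splitting a highly connected graph among several rounds of routing come from work on disjoint paths \cite{And10,Chu12,CL12,RZ10}. Telescoping name lengths are standard for tree labelings, and Knauer \cite{Kna26} uses a similar recursion for regular matroids. Reed--Solomon shares were brought to EFT labels in \cite{LPS25}. Our walks are motivated by the random-walk view of Schur complements \cite{DGGP19}. Parter and Tzalik \cite{PT26}, whose term ``hidden edge'' we use, also halve a graph repeatedly by discrepancy methods, in order to build centralized oracles.

\section{Preliminaries}

We assume that $G$ is simple and connected; otherwise each label also names its component. We also assume that $n$ exceeds a suitable constant. Logarithms are binary, $\ell$ is the least power of two with $\ell\ge\log n$, and $\Oh(\cdot)$ hides a factor $(\log\log n)^{O(1)}$. Thus $\Oh(1)=o(\ell)$. Auxiliary graphs may have loops and parallel edges, and always have size $n^{O(1)}$.

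\paragraph{Cuts, Cycles, and Routes.} We treat edge sets of a graph $H$ as vectors over $\F_2$. A \emph{cut} is a set $\delta(S)$, consisting of the edges with exactly one end in $S\subseteq V(H)$. The graph has \emph{expansion} $\alpha$ if $|\delta(S)|\ge\alpha|S|$ whenever $|S|\le|V(H)|/2$. A \emph{cycle} is an edge set with all degrees even, and $\Zcal(H)$ is the space of cycles. The cuts are exactly the edge sets orthogonal to $\Zcal(H)$.

A \emph{route} with ends $x,y$ is an edge set whose vertices of odd degree are $x$ and $y$, or a cycle if $x=y$. Every walk gives a route by reduction modulo $2$. A route meets $\delta(S)$ an odd number of times exactly when $S$ separates its ends. If a Hamiltonian path $P$ is fixed, the \emph{closure} of a route $R$ is the cycle $\cl R=R+P[x,y]$. Extending $R$ along $P$ does not change its closure. The closures $\cl e$ of single edges span $\Zcal(H)$.

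For an edge set $N$ and a real function $g$ on the vertices, put $\Ecal_N(g)=\sum_{uv\in N}(g(u)-g(v))^2$.

\paragraph{Embeddings.} An \emph{embedding} $\pi$ of $H'$ in $H$ maps vertices to vertices, not necessarily injectively, and gives each edge $h=xy$ of $H'$ a nonempty list of routes with ends $\pi(x),\pi(y)$. Lists have one route unless we say otherwise. The first route is denoted $\pi(h)$. Extended linearly, $\pi$ maps cycles to cycles. The \emph{congestion} on an edge of $H$ is the number of listed routes containing it. We often use the fact that visiting any set of vertices of a tree in preorder embeds a path or cycle on that set with congestion $2$.

\paragraph{Known Results.} We rely on the following theorems. The first extends from simple graphs to multigraphs by subdividing edges.

\begin{theorem}[\cite{Kna26,LPS26}]\label{thm:basis}
A connected graph with $m\ge2$ edges has a cycle basis in which each edge lies on $O(\log m)$ cycles. It also has fully correct EFT connectivity labels of $O(\log^2m)$ bits, for any number of faults, with polynomial query time. Both can be computed in polynomial time.
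\end{theorem}

\begin{theorem}[Kadison--Singer \cite{MSS15}; algorithm in \cite{EJ26}]\label{thm:ks}
Let $Q$ be a positive definite quadratic form, and let $\xi_i$ be finitely many linear forms with $\sum_i\xi_i^2\le Q$ and $\xi_i^2\le\varepsilon Q$ for all $i$. Then some index set $I$ satisfies $|2\sum_{i\in I}\xi_i^2-\sum_i\xi_i^2|\le O(\sqrt\varepsilon)\,Q$. For rational input, $I$ can be found in polynomial time.
\end{theorem}

\begin{theorem}[Lopsided local lemma \cite{ES91,MT10}]\label{thm:lll}
Consider finitely many independent finite random variables, and bad events that each prescribe the values of some variables. Write $A\sim A'$ if $A$ and $A'$ prescribe different values for a common variable. Suppose that numbers $x_A\in(0,1/2]$ satisfy $\Pr[A]\le x_A\exp(-2\sum_{A'\sim A}x_{A'})$ for all $A$. Then some outcome avoids all bad events. Moreover, if we repeatedly resample the variables of a bad event that holds, selected by any rule, then $A$ is resampled at most $2x_A$ times in expectation.
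\end{theorem}

\begin{theorem}[Cut-matching game \cite{KRV09}]\label{thm:krv}
Given a set of even size $k$, one can adaptively propose $O(\log^2k)$ bisections, in expected polynomial time, so that the following holds. If each bisection is answered by an arbitrary perfect matching between its halves, then the union of the matchings has expansion $\Omega(1)$.
\end{theorem}

\section{The Labeling Scheme}\label{sec:scheme}

Our main theorem is the following.

\begin{theorem}\label{thm:main}
There is a deterministic query algorithm for which the following hold.
\begin{itemize}
\item Every $n$-vertex graph $G=(V,E)$ has a labeling of $V\cup E$ with $\log n\cdot(\log\log n)^{O(1)}$ bits per label such that, for all $s,t\in V$ and all $F\subseteq E$, the algorithm decides from the labels of $s$, $t$ and $F$ whether $s$ and $t$ are connected in $G-F$. It takes $\poly(|F|,\log n)$ time.
\item A randomized algorithm with polynomial expected running time outputs such a labeling with probability at least $1-n^{-10}$.
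\end{itemize}
\end{theorem}

In Section~\ref{sec:tests} we set up a way to combine partial labelings, and we state our result for local expanders, Theorem~\ref{thm:local}. Sections~\ref{sec:decomp} and~\ref{sec:labels} derive the first part of Theorem~\ref{thm:main} from it. The second part is proved in Section~\ref{sec:algo}.

\subsection{Tests and Their Costs}\label{sec:tests}

A \emph{test} on a graph $H$ consists of distinct labels for the edges and a decoder that knows $n$ but not $H$. Given the labels of any $F\subseteq E(H)$, the decoder outputs, in $\poly(|F|,\log n)$ time, a basis of a linear space $\Kcal_F$ of subsets of $F$. This space must contain every cut that is a subset of $F$.

Let $\Acal$ and $\Acal'$ be sets of cycles. The test \emph{proves} $\Acal\Rightarrow\Acal'$ if, for every $F$, each $K\in\Kcal_F$ that is orthogonal to $\Acal$ is also orthogonal to $\Acal'$. It \emph{certifies} $\Acal'$ if it proves $\emptyset\Rightarrow\Acal'$. A test that certifies $\Zcal(H)$ outputs exactly the cuts inside $F$.

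We will need some edges to have shorter labels than others. For positive edge weights $w$, put
\[
\|e\|_w=\log\frac{w(E(H))}{w(e)}+\log\ell .
\]
An implication holds at \emph{cost} $c(e)$ on edge $e$ if, for every $w$, it is proved by a test that gives each edge $e$ at most $c(e)\|e\|_w$ bits. By concatenating labels and intersecting output spaces, we can chain implications, and their costs add up to a constant factor. All costs, congestions and list lengths below are $\ell^{O(1)}$.

\paragraph{Names.} Suppose that each edge refers to $\ell^{O(1)}$ objects from a linearly ordered set. The objects can be given distinct \emph{names}, from which their order can be read, so that each reference has cost $O(1)$. Following \cite{GM59}, give an object the total weight of the edges that refer to it. These weights sum to at most $\ell^{O(1)}w(E(H))$. Divide $[0,1)$ into consecutive intervals with proportional lengths, and name each object by a shortest binary fraction in its interval. A name stored on $e$ then has $O(\|e\|_w)$ bits.

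This has three consequences. First, tests on several graphs combine to a test on their disjoint union, if each edge names its graph. Second, a family of cycles with $c(e)$ members through $e$ can be certified at cost $O(1+c(e))$: each edge names its cycles, and the decoder solves the parity constraints. We call this certifying them \emph{directly}. Third, by Theorem~\ref{thm:basis},
\begin{equation}\label{eq:basic}
\text{$\Zcal(H)$ can be certified at cost $O(\log m)$ if $H$ has at most $m$ edges, $m\ge2$.}
\end{equation}

Tests can also be transported along embeddings. An edge with many routes may carry a proportionally longer label.

\begin{lemma}\label{lem:embed}
Let $\pi$ embed $H'$ in $H$, with $b(h)$ routes for edge $h$ and congestion $\gamma(e)$ on edge $e$. If $\Acal\Rightarrow\Acal'$ holds in $H'$ at cost $c\cdot b(h)$, where $c\ge1$, then $\pi\Acal\Rightarrow\pi\Acal'$ holds in $H$ at cost $O(1+c\,\gamma(e))$.
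\end{lemma}
\begin{proof}
Given $w$, let $w'(h)$ be $w(E(H))/|E(H')|$ plus the total weight of the routes of $h$. Then $\|h\|_{w'}=O(\|e\|_w)$ for every $e$ on a route of $h$. Take the test on $H'$ for $w'$, and split the label of $h$ into $b(h)$ nearly equal pieces. Every edge on the $i$th route of $h$ stores the name of $h$, the numbers $i$ and $b(h)$, and the $i$th piece. Every edge also stores its own name.

Let $F'$ be the set of edges of $H'$ all of whose routes meet $F$. The decoder recovers their labels and computes $\Kcal_{F'}$. For $K\subseteq F$, let $K'=\{h:|K\cap\pi(h)|\text{ is odd}\}$. The map $K\mapsto K'$ is linear and known to the decoder, which outputs $\{K\subseteq F:K'\in\Kcal_{F'}\}$.

If $K=\delta(S)\subseteq F$, then $K'=\delta(\pi^{-1}S)$, and every route of an edge of $K'$ meets $K$. Hence $K'\subseteq F'$, and $K$ is in the output. Finally, $K$ is orthogonal to $\pi(C)$ exactly when $K'$ is orthogonal to $C$, so the implication carries over.
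\end{proof}

Fix a small absolute constant $\phi>0$, and let $M=\ell^{345}$. We call $H$ a \emph{local expander} if
\[
|\delta(A)|\ge\phi\min\{|A|,\ |V(H)\setminus A|,\ M\}\qquad\text{for all }A\subseteq V(H).
\]
Most of the paper is devoted to the next theorem. Its proof is completed in Section~\ref{sec:finish}.

\begin{theorem}\label{thm:local}
If $H$ is a local expander of maximum degree $\Oh(1)$, then $\Zcal(H)$ can be certified at cost $\Oh(1)$.
\end{theorem}

\subsection{Decomposition into Local Expanders}\label{sec:decomp}

Given a partition of the vertices of a graph, call an edge \emph{outer} if it joins different parts. Each outer edge has two \emph{darts}, one located at each of its endpoints.

\begin{lemma}\label{lem:decomp}
Let $C$ be a connected graph of maximum degree at most $3$, with $|C|\ge2$ vertices. Its vertices can be partitioned into connected parts $X$ with $|X|\le|C|/2$ and $|\delta(X)|\le M$ so that the following holds. For each part $X$ there is a connected graph $H_X$ on the darts in $X$, embedded in $C[X]$ with congestion $\Oh(1)$, where each dart is mapped to its location. The graphs $H_X$ and the outer edges together form a local expander $H$ of maximum degree $\Oh(1)$.
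\end{lemma}
\begin{proof}
Let $\psi(x)=x(1+\log x/\log M)$. On $[1,M]$ we have $x\le\psi(x)\le2x$ and $0\le\psi'(x)\le3$. Start from the partition into singletons and apply the following moves as long as possible. Both preserve the bounds on $|X|$ and $|\delta(X)|$, and both decrease the potential $\sum_X\psi(|\delta(X)|)$.
\begin{itemize}
\item \emph{Split} a part into two sets that contain $a$ and $b$ darts, $1\le a\le b$, and are joined by $c<a/(12\log M)$ edges. Since $\psi(a+b)-\psi(a)-\psi(b)\ge a/\log M$, the potential drops by at least $a/\log M-6c\ge1/(2\log M)$.
\item \emph{Merge} a union $Y$ of parts if $|Y|\le|C|/2$, $|\delta(Y)|\le M$, and $Y$ contains more than $2|\delta(Y)|$ darts. The potential drops by at least $1$.
\end{itemize}
At the end each part $X$ is connected, since every component of $C[X]$ contains a dart and no split applies. For the same reason, the max-flow min-cut theorem shows that the halves of any bisection of an even set of darts in $X$ can be matched by paths in $C[X]$ with congestion $\lceil12\log M\rceil$. Theorem~\ref{thm:krv} gives a graph $H_X$ with degree $O(\log^2M)$, congestion $O(\log^3M)$, and expansion $\alpha=\Omega(1)$. If the number of darts is odd, we set one aside and attach it afterwards by a single edge.

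Let $A\subseteq V(H)$ have $c$ leaving edges. Moving at most $c/\alpha$ darts across the cut puts each $H_X$ entirely on one side, and then at most $c'=c(1+1/\alpha)$ outer edges cross. One side now corresponds to at most $|C|/2$ vertices of $C$. If $c'\le M$, this side has at most $2c'$ darts, because no merge applies. So either $c'>M$ or $\min\{|A|,|V(H)\setminus A|\}\le3c'$. Thus $H$ is a local expander for $\phi\le\alpha/(3+3\alpha)$.
\end{proof}

\subsection{The Labels}\label{sec:labels}

Replace every vertex of $G$ by a path with one node per incident edge. The new graph $G'$ has maximum degree at most $3$ and at most $n^2$ vertices. Its cuts that avoid the new edges are exactly the cuts of $G$. Apply Lemma~\ref{lem:decomp} to $G'$, and recursively to each part with at least two vertices. We call the graphs to which the lemma is applied \emph{clusters}.

\paragraph{Edge Labels.} Consider a cluster $C$ and its local expander $H$. Give weight $|X|$ to the edges of $H_X$ and weight $1$ to the outer edges. The total weight is at most $\ell^{O(1)}|C|$. Take the test of Theorem~\ref{thm:local} for these weights. An outer edge stores its own label, which has $\Oh(\log n)$ bits. An edge inside a part $X$ stores the labels of the $\Oh(1)$ edges of $H_X$ routed through it. It also stores the rank of $X$ among the parts in order of decreasing size, which is at most $|C|/|X|$. Since $|C|/|X|\ge2$, this takes $\Oh(\log(|C|/|X|))$ bits. These terms telescope over the clusters containing a given edge, so each edge receives $\Oh(\log n)$ bits in total.

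\paragraph{Finding the Cuts in $F$.} A cluster is identified by its sequence of ranks. For each cluster that meets $F$, we run the decoder of $H$ and pull its output back as in Lemma~\ref{lem:embed}. This certifies the image of $\Zcal(H)$.

A cycle of $C$ uses an even number of darts in each part, and each $H_X$ is connected. Hence the cycle agrees on the outer edges with the image of a cycle of $H$, and the difference is a sum of cycles inside the parts. By induction, the certified cycles span $\Zcal(G')$. We therefore obtain a basis of the space of cuts of $G$ inside $F$.

\paragraph{Answering a Query.} The last step is that of \cite{DP21}. Ancestry labels of $O(\log n)$ bits for a spanning tree of $G$ tell which edges of $F$ lie on the tree path from $s$ to $t$. The two vertices are disconnected in $G-F$ exactly when some cut inside $F$ meets this path an odd number of times, and it suffices to check a basis. This proves the first part of Theorem~\ref{thm:main}.

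\section{Sparsification via Random Walks}\label{sec:walks}

In this section $\Lambda$ is a power of two with $\ell\le\Lambda\le\ell^{O(1)}$. We reduce a graph in which small sets expand to a graph with $\Lambda$ times fewer vertices, at cost only $\Oh(1)$. Section~\ref{sec:expose} shows how to remove a set of edges that is spectrally dominated by the remaining ones, and Section~\ref{sec:halve} applies this $O(\log\Lambda)$ times.

\subsection{Exposing Hidden Edges}\label{sec:expose}

\begin{lemma}\label{lem:walk}
Let $J$ have maximum degree $d=\Oh(1)$. Let its edges be partitioned into a Hamiltonian path $P$ and two sets $N,D$ with
\begin{equation}\label{eq:dom}
\Ecal_D(g)\le6\bigl(\Ecal_N(g)+\|g\|_2^2/\Lambda\bigr)\qquad\text{for all }g:V(J)\to\mathbb R,
\end{equation}
and let its vertices be partitioned into groups of size at most $\Lambda$. Then there is a family $\Rcal$ of routes, with $\Oh(1)$ routes through each edge and $\Oh(1)$ ends in each group, such that
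\[
\{\cl e:e\in N\}\cup\{\cl R:R\in\Rcal\}\ \Rightarrow\ \Zcal(J)
\]
holds at cost $\Oh(1)$.
\end{lemma}

\paragraph{The Random Walk.} Give conductance $c_e=96$ to the non-loop edges of $N$, conductance $1$ to the non-loop edges of $D$, and conductance $0$ to all other edges. Let $\omega=96d$. In one step, the walk takes each incident edge $e$ with probability $c_e/\omega$ and otherwise stays put. This chain is symmetric. Let $\nu$ be the law of the two-sided infinite stationary walk, scaled so that being at a given vertex at a given time has mass $\omega$. Then traversing $e$ in a given direction at a given step has mass $c_e$.

A \emph{candidate} is a possible trajectory $W$ of $h\in\{4,8,\dots,\Lambda\}$ steps that uses at least one edge. It is \emph{long} if $h=\Lambda$. Its \emph{intensity} is
\[
\mu(W)=\frac\beta h\cdot\nu(\text{steps $1,\dots,h$ form }W),\qquad\text{where }\beta=80\ln\Lambda .
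\]
A candidate \emph{loads} the edges it uses and, if it is long, the groups containing its ends. The candidates that load a given edge have total intensity at most $2\beta c_e\log\Lambda$. For a group the bound is $2\beta\omega$. Both are at most $\theta:=2\beta\omega\log\Lambda=\Oh(1)$.

\paragraph{Witnesses.} A \emph{pattern} is a nonempty set $Z\subseteq D$ together with a coloring of the endpoints of its edges, such that each edge of $Z$ has one black and one white end. All other vertices are uncolored. A step along an edge of $Z$ is a \emph{crossing}. A crossing of a candidate $W$, say from $x$ to $y$, is \emph{exposed} if both of the following hold.
\begin{itemize}
\item Following $W$ forward from $y$ without making another crossing, we reach a vertex colored oppositely to $y$, or $W$ is long and we reach its end.
\item Following $W$ backward from $x$ without making another crossing, we reach a vertex colored oppositely to $x$, or $W$ is long and we reach its start.
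\end{itemize}
A candidate with an exposed crossing is a \emph{witness} for the pattern. Later, $Z$ will consist of hidden edges, colored by the sides of a cut. Being a witness does not depend on the rest of that cut or on the failed edges, so we only have to count patterns.

\begin{claim}\label{cl:witness}
The witnesses for a pattern with $k$ edges have total intensity at least $5k\ln\Lambda$.
\end{claim}
\begin{proof}
Consider the walk that is killed with probability $1/\Lambda$ before each step. Let $u(x)=0$ for black $x$. For other $x$, let $u(x)$ be the probability that the killed walk from $x$ reaches a black vertex and does so for the first time by a crossing. Let $\mathbf L$ be the Laplacian with conductances $c_e$. Conditioning on the first step gives
\[
(\mathbf Lu)(x)+\frac{\omega}{\Lambda-1}\,u(x)=\deg_Z(x)\qquad\text{for every non-black }x.
\]
Let $\sigma=\sum_{e\in Z}u(\text{white end of }e)$. Multiply the equation by $u(x)$ and sum over $x$. By \eqref{eq:dom} and the Cauchy--Schwarz inequality,
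\[
\sigma=u^{\mathsf T}\mathbf Lu+\frac{\omega}{\Lambda-1}\|u\|_2^2\ \ge\ 96\bigl(\Ecal_N(u)+\|u\|_2^2/\Lambda\bigr)\ \ge\ 16\,\Ecal_Z(u)\ \ge\ 16\sigma^2/k .
\]
Hence $\sigma\le k/16$. The killed walk survives $\Lambda$ steps with probability at least $1/4$. So the ordinary walk from a white vertex $y$ makes a crossing within $\Lambda$ steps, without an earlier visit to a black vertex, with probability at most $4u(y)$. Over the edges of $Z$ these probabilities sum to at most $k/4$. The same holds with the colors exchanged.

Call a crossing of the two-sided walk \emph{good} if this event occurs neither for the forward walk from its head nor for the backward walk from its tail. By reversibility, and since each edge has two directions, the event that a given step is a good crossing has mass at least $2(k-k/4-k/4)=k$.

Let the \emph{gap} of a crossing be the larger of the times to the previous and to the next crossing. Let its \emph{scale} be the least power of two that is at least four times the gap, or $\Lambda$ if that is smaller. A crossing of scale $h$ has gap greater than $h/8$. Let $\gamma_h$ be the mass of the event that a given step is a good crossing of scale $h$, so that $\sum_h\gamma_h\ge k$.

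Suppose that step $i\in(h/4,3h/4]$ is a good crossing of scale $h$. We claim that it is exposed in the candidate formed by steps $1,\dots,h$. If $h<\Lambda$, both neighboring crossings are among these steps, and by goodness an oppositely colored vertex is reached before each. If $h=\Lambda$, then in each direction an oppositely colored vertex or an end of the candidate is reached before any other crossing.

At most eight steps in $(h/4,3h/4]$ are crossings of scale $h$. Indeed, apart from the first and last crossing in this range, each of them borders an interval of length greater than $h/8$ between consecutive crossings in the range, and there are at most three such intervals. So the witnesses have total intensity at least
\[
\sum_h\frac\beta h\cdot\frac{h/2}{8}\,\gamma_h\ \ge\ \frac{\beta k}{16}=5k\ln\Lambda.\qedhere
\]
\end{proof}

\paragraph{Choosing the Walks.} A set of candidates \emph{links} a pattern $Z$ if any two edges of $Z$ are joined by a sequence of edges of $Z$ in which consecutive edges lie on a common candidate from the set. A pattern with one edge is always linked. Let $\eta=\lceil18\theta\rceil=\Oh(1)$.

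\begin{claim}\label{cl:choose}
There is a set $\Wcal$ of candidates such that fewer than $\eta$ of them load any edge or group, and every pattern linked by $\Wcal$ has a witness in $\Wcal$.
\end{claim}
\begin{proof}
Choose each candidate $W$ independently with probability $1-\exp(-\mu(W))\le\mu(W)$. It suffices to avoid the following bad events $A$. We discard those that are impossible.
\begin{itemize}
\item \emph{Type I.} Given a pattern $Z$ with $k$ edges and a minimal set $\Wcal_A$ of candidates that links it, so that $|\Wcal_A|<k$: all of $\Wcal_A$ is chosen, and no witness for $Z$ is. Put $|A|=k+|\Wcal_A|$. By Claim~\ref{cl:witness}, $\Pr[A]\le\Lambda^{-5k}\prod_{W\in\Wcal_A}\mu(W)$.
\item \emph{Type II.} Given a set $\Wcal_A$ of $\eta$ candidates that load a common edge or group: all of $\Wcal_A$ is chosen. Put $|A|=\eta$.
\end{itemize}
Say that $A$ \emph{involves} the edges of its pattern, if it has one, and the edges of the candidates in $\Wcal_A$. Each event involves between $1$ and $\Lambda|A|$ edges. If $A\sim A'$, then one event requires a candidate that is a witness for the pattern of the other, so they involve a common edge. Set $x_A=3^{|A|}\Pr[A]$. We show that for every edge $e$,
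\begin{equation}\label{eq:lll}
\sum_{A\text{ involves }e}x_A\le\frac1{2\Lambda}.
\end{equation}
This gives $x_A\le1/2$ and $2\sum_{A'\sim A}x_{A'}\le|A|$, so Theorem~\ref{thm:lll} applies.

Consider a Type I event that involves $e$ and whose pattern has $k$ edges. Take a spanning tree of the incidence graph between $Z$ and $\Wcal_A$, rooted at $e$ or at a candidate through $e$. There are two kinds of root, and at most $16^k$ rooted plane trees with at most $2k$ nodes. For a fixed shape, sum $\prod\mu(W)$ over all ways to fill in the nodes. Each candidate contains its parent edge, or $e$, and so contributes a factor at most $\theta$. Each edge other than the root lies on its parent candidate, and so contributes a factor at most $\Lambda$. There are at most $2^k$ colorings. Since $\theta\le\Lambda$ and $\Lambda$ is large, the sum of $x_A$ over these events is at most
\begin{equation}\label{eq:typeI}
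2\cdot16^k\cdot(\theta\Lambda)^k\cdot2^k\cdot9^k\cdot\Lambda^{-5k}\le\Lambda^{-2k}.
\end{equation}
The sum over all $k\ge1$ is at most $1/(4\Lambda)$.

A Type II event that involves $e$ is specified by a candidate through $e$, one of the at most $\Lambda+2$ objects it loads, and a set of $\eta-1$ further candidates loading that object. These events contribute at most $(\Lambda+2)(3\theta)^\eta/(\eta-1)!\le(\Lambda+2)\eta2^{-\eta}\le1/(4\Lambda)$, as $\eta\ge80\ln\Lambda$. This proves \eqref{eq:lll}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:walk}]
Take $\Wcal$ from Claim~\ref{cl:choose}, and let $\Rcal$ consist of the routes given by its long members. For $W\in\Wcal$, let $J_W$ be the subgraph formed by the edges of $W$. Theorem~\ref{thm:basis} gives $J_W$ \emph{local} connectivity labels of $O(\log^2\Lambda)$ bits.

Name the vertices in their order along $P$. Each edge $e$ stores its own name, the names of its endpoints, and whether it belongs to $P$. For each $W\in\Wcal$ through $e$, it stores the name of $W$ and the local labels of $e$ and its endpoints. If $W$ is long, $e$ also stores the names and local labels of the ends of $W$. The cost is $\Oh(1)$.

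For $K\subseteq F$, let $S_K$ be the set of vertices that are preceded on $P$ by an odd number of edges of $K$. For a vertex whose name is known, membership in $S_K$ is a known linear function of $K$. Call a vertex \emph{visible} on $W$ if it is an endpoint of a failed edge of $W$, or if $W$ is long and the vertex is one of its ends. The decoder outputs the space of all $K\subseteq F$ that satisfy two sets of linear constraints.
\begin{enumerate}
\item[(a)] An edge of $F$ belongs to $K$ exactly when $S_K$ separates its endpoints.
\item[(b)] For each $W\in\Wcal$ that meets $F$, the set $S_K$ separates no two visible vertices that are connected in $J_W-F$.
\end{enumerate}
A cut $K\subseteq F$ equals $\delta(S_K)$, and so satisfies both.

Conversely, let $K$ satisfy (a) and (b) and be orthogonal to the closures of $N$ and of $\Rcal$. Write $S=S_K$. Then (b) holds also for those $W\in\Wcal$ that avoid $F$: such a walk has no visible vertices unless it is long, and then orthogonality to its closure puts its ends on the same side. Let $Z^*=\delta(S)\setminus F$ be the set of hidden edges. It avoids $P$ by the definition of $S$, and it avoids $N$ by orthogonality. If $Z^*$ is empty, then $K=\delta(S)$ by (a), and we are done.

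Otherwise, let $Z$ be a maximal subset of $Z^*$ linked by $\Wcal$, with its endpoints colored according to their side of $S$. It has a witness $W\in\Wcal$, and by maximality every hidden edge of $W$ lies in $Z$. Take an exposed crossing of $W$, from $x$ to $y$. Follow $W$ forward from $y$, and stop when the next step is along an edge of $F\cup Z$ or when $W$ ends. We use no edge of $\delta(S)$, so we stay on the side of $y$ and meet no oppositely colored vertex. Since the crossing is exposed, we must have stopped at a failed edge or at the end of a long walk. Thus $y$ is joined in $J_W-F$ to a visible vertex on its own side. The same holds for $x$. These two visible vertices lie on opposite sides and are connected in $J_W-F$ through the hidden edge $xy$, which contradicts (b).
\end{proof}

\subsection{Repeated Halving}\label{sec:halve}

\begin{lemma}\label{lem:sparsify}
Let $H$ have maximum degree $d=\Oh(1)$ and a Hamiltonian path $P$, and suppose that $|\delta(A)|\ge\phi|A|$ whenever $|A|\le\Lambda^3$. Cut $P$ into segments with between $\Lambda$ and $2\Lambda$ vertices, and let $U$ be the set of their first vertices. There is a connected graph $B$ on $U$ of maximum degree $\Oh(1)$, with an embedding $\pi$ in $H$ that fixes $U$ and has congestion $\Oh(1)$, such that $\pi\Zcal(B)\Rightarrow\Zcal(H)$ holds at cost $\Oh(1)$.
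\end{lemma}
\begin{proof}
Let $\kappa=50d/\phi^2$. Let $s_0=\Theta(\kappa\log^2\Lambda)$ be a power of two, with a large implied constant. Put $s_j=2^js_0$, and define $L$ by $s_L=\Lambda$. The segments are the \emph{level-$L$ blocks}. Halving them repeatedly, as evenly as possible, gives level-$j$ blocks with between $s_j$ and $2s_j$ vertices for $0\le j\le L$. Let $\Fcal_j$ be the space of real functions on $V(H)$ that are constant on level-$j$ blocks. Write $\Ecal=\Ecal_{E(H)}$ and $Q(g)=\Ecal(g)+\|g\|_2^2/(s_0\Lambda)$.

\medskip\noindent\underline{Step 1: a pointwise bound.} We show that
\begin{equation}\label{eq:point}
g(v)^2\le\kappa\,Q(g)/s_j\qquad\text{for all }g\in\Fcal_j\text{ and }v\in V(H).
\end{equation}
Replacing $g$ by $|g|$, assume $g\ge0$. Sort its values as $g_1\ge g_2\ge\cdots$, so that $g_1=g_{s_j}$. Let $a\le\Lambda^3/2$. For each threshold $z\in[g_{2a},g_a)$, at least $\phi a$ edges leave $\{g>z\}$, and all of them are among the at most $2ad$ edges that touch the top $2a$ vertices. Integrating over $z$ and applying the Cauchy--Schwarz inequality gives $\phi a(g_a-g_{2a})\le\sqrt{2ad\,\Ecal(g)}$. Summing over $a=s_j,2s_j,\dots,\Lambda^3/2$ yields
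\[
g_1\le\frac{\|g\|_2}{\Lambda^{3/2}}+\frac5\phi\sqrt{\frac{d\,\Ecal(g)}{s_j}} .
\]
Squaring and using $s_0s_j\le\Lambda^2$ gives \eqref{eq:point}.

\medskip\noindent\underline{Step 2: halving the edges.} We construct $E(H)=E_0\supseteq\dots\supseteq E_L$ such that, for $0\le j<L$, no edge of $E_{j+1}$ lies inside a level-$j$ block, and
\begin{equation}\label{eq:half}
|2^i\Ecal_{E_i}(g)-\Ecal(g)|\le\frac{i}{2L}\,Q(g)\qquad\text{for }g\in\Fcal_j\text{ and }i\in\{j,j+1\}.
\end{equation}
The case $i=j$ is trivial for $j=0$, and otherwise it follows from the previous round, as $\Fcal_j\subseteq\Fcal_{j-1}$. For $uv\in E_j$, consider the linear form $g(u)-g(v)$ on $\Fcal_j$. The squares of these forms sum to at most $2^{1-j}Q$, and by \eqref{eq:point} each is at most $(2\kappa/s_0)\cdot2^{1-j}Q$. Theorem~\ref{thm:ks} gives $E_{j+1}\subseteq E_j$ with
\[
|2^{j+1}\Ecal_{E_{j+1}}-2^j\Ecal_{E_j}|\le O\bigl(\sqrt{\kappa/s_0}\bigr)\,Q\le Q/(2L)\quad\text{on }\Fcal_j .
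\]
Deleting from $E_{j+1}$ the edges inside level-$j$ blocks does not change its energy on $\Fcal_j$. This completes the round.

Applying \eqref{eq:half} with $i=j+1$ to the indicator of a level-$j$ block shows that the block contains $O(s_0d)$ ends of edges of $E_{j+1}$. Hence for every $j\le L$, each level-$j$ block contains $O(s_0d)=\Oh(1)$ ends of edges of $E_j$. Using both cases of \eqref{eq:half}, we also get, for $g\in\Fcal_j$,
\begin{equation}\label{eq:layer}
\Ecal_{E_j}(g)\le\tfrac32\cdot2^{-j}Q(g)\le6\,\Ecal_{E_{j+1}}(g)+\frac{3\|g\|_2^2}{s_j\Lambda}.
\end{equation}

\medskip\noindent\underline{Step 3: the tests.} For $j<L$, let $J_j$ have one vertex for each level-$j$ block. Its edges are a Hamiltonian path through the blocks in order, together with $N=E_{j+1}$ and $D=E_j\setminus E_{j+1}$. Embed $J_j$ in $H$ by mapping each block to its first vertex, routing the path along $P$, and extending each edge of $E_j$ along $P$. The degree and the congestion are $\Oh(1)$, and the embedding maps closures to closures. Since blocks have at most $2s_j$ vertices, \eqref{eq:layer} implies \eqref{eq:dom}.

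Apply Lemma~\ref{lem:walk} to $J_j$, with the blocks of each segment forming a group, and then apply Lemma~\ref{lem:embed}. We get a family $\Rcal_j$ of routes in $H$, with $\Oh(1)$ routes through each edge and $\Oh(1)$ ends in each segment, such that
\[
\{\cl e:e\in E_{j+1}\}\cup\{\cl R:R\in\Rcal_j\}\Rightarrow\{\cl e:e\in E_j\}
\]
holds at cost $\Oh(1)$.

To form $B$, join consecutive vertices of $U$ by edges routed along $P$. Then extend each member of $E_L\cup\bigcup_j\Rcal_j$ along $P$ to the first vertices of the segments containing its ends, and add an edge with this route. The degree and congestion of $B$ are $\Oh(1)$, and $\pi\Zcal(B)$ contains the closures of $E_L$ and of every $\Rcal_j$. Chaining the $L\le\log\Lambda$ implications gives the closures of $E_0$, which span $\Zcal(H)$.
\end{proof}

\section{Tests for Local Expanders}\label{sec:local}

It remains to certify the cycles of the graph $B$ from Lemma~\ref{lem:sparsify}. Iterating that lemma would take about $\log n/\log\log n$ rounds, whose costs would fall on the same edges. We proceed in three steps instead.
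\begin{enumerate}
\item In an expander of high degree, each edge of $B$ can be given $\ell$ routes, which pays for the labels of \eqref{eq:basic} (Section~\ref{sec:routers}).
\item By partitioning edges into such expanders, we handle any graph whose vertices are pairwise highly connected in a host graph (Section~\ref{sec:high}).
\item In a local expander, each vertex of $B$ can be given a private hypercube, which behaves like a single highly connected vertex (Section~\ref{sec:hubs}).
\end{enumerate}

\subsection{Expanders of High Degree}\label{sec:routers}

A \emph{router} is a connected loopless graph with at least two vertices whose lazy random walk has spectral gap at least $\ell^{-3}$. The next lemma collects two standard facts.

\begin{lemma}\label{lem:router}
\emph{(a)} A loopless graph with $m\ge1$ edges and at most $k$ vertices contains vertex-disjoint routers of minimum degree at least $m/(4k)$ that together have at least $m/2$ edges.

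\emph{(b)} In a router, any list of vertex pairs in which each vertex $v$ occurs at most $\deg(v)/\ell^9$ times can be joined by edge-disjoint routes.
\end{lemma}
\begin{proof}
(a) Repeatedly delete a vertex of degree less than $m/(4k)$, or split a component whose gap is less than $\ell^{-3}$ along a cut of conductance $O(\ell^{-3/2})$, which exists by Cheeger's inequality. Deletions remove at most $m/4$ edges. Charging each cut to its side of smaller volume shows that splits remove $O(\ell^{-3/2}m\log m)\le m/4$ edges.

(b) After $\tau=O(\ell^4)$ steps, the lazy walk from any vertex is at each vertex $z$ with at least half the stationary probability of $z$. For each pair independently, draw $z$ from the stationary distribution, and join both vertices to $z$ by $\tau$-step walks conditioned to end there. The law of each walk is at most twice the unconditioned law. If $\deg(v)$ unconditioned walks start at every $v$, each edge is used once per step in expectation. So our walks use each edge at most $2\tau/\ell^9$ times in expectation.

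Declare it a bad event that two specific pairs receive two specific outcomes that share an edge. The bad events concerning a given pair have total probability at most $2\tau\cdot2\tau/\ell^9=o(1)$. Theorem~\ref{thm:lll} applies with $x_A=2\Pr[A]$.
\end{proof}

\begin{lemma}\label{lem:dense}
Let $X$ be a router of minimum degree at least $2\ell^{33}$. There is a connected graph $B_X$ on $V(X)$, with an embedding $\pi$ in $X$ that fixes the vertices, has $\ell$ routes per edge and has congestion $\Oh(1)$, such that $\pi\Zcal(B_X)\Rightarrow\Zcal(X)$ holds at cost $\Oh(1)$.
\end{lemma}
\begin{proof}
Replace each vertex $v$ by a \emph{gadget}, a constant-degree graph of expansion $\phi$ with one node for each edge at $v$. Add a Hamiltonian path that runs through the gadgets one at a time, in the preorder of a spanning tree of $X$. The resulting graph embeds in $X$ with congestion $3$, with empty routes for the edges inside gadgets, and its cycles map onto $\Zcal(X)$. A set of at most $\ell^{33}$ nodes fills at most half of each gadget, so Lemma~\ref{lem:sparsify} applies with $\Lambda=\ell^{11}$.

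The gadget of $v$ contains at least one and at most $2\deg(v)/\ell^{11}$ vertices of the resulting graph $B$. Identify them with $v$ to obtain $B_X$. Cycles of $B$ remain cycles of $B_X$, so Lemma~\ref{lem:embed} gives the implication. The degree of $v$ in $B_X$ is $\Oh(\deg(v)/\ell^{11})$, so Lemma~\ref{lem:router}(b) supplies $\ell-1$ further routes for each edge.
\end{proof}

\subsection{Highly Connected Vertices}\label{sec:high}

We first suppose that a Hamiltonian path may carry long labels.

\begin{lemma}\label{lem:chords}
If $H$ has a Hamiltonian path $P$, then $\Zcal(H)$ can be certified at cost $\ell^{36}$ on the edges of $P$ and $\Oh(1)$ on all other edges.
\end{lemma}
\begin{proof}
Let $\Delta=\ell^{34}$. We remove the edges of $E(H)\setminus P$ in stages. Let $T$ be the set of those that remain, and suppose that $|T|\ge\Delta$. Sort the $2|T|$ ends of these edges along $P$, and divide them into consecutive groups of $\Delta$ ends, the last possibly smaller. There are at most $3|T|/\Delta$ groups. View $T$ as a graph on the groups. Embed it in $H$ by mapping each group to its first vertex and extending each edge along $P$. This puts congestion at most $\Delta$ on $P$.

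If at least half of the edges of $T$ are loops of this graph, certify their closures directly and remove them. Otherwise, Lemma~\ref{lem:router}(a) gives routers of minimum degree at least $\Delta/24\ge2\ell^{33}$ with at least $|T|/4$ edges in total, and we remove these edges. After $O(\ell)$ stages fewer than $\Delta$ edges remain, and we certify their closures directly.

The routers of all stages and the directly certified cycles together have congestion $O(\Delta\ell)$ on $P$ and $1$ elsewhere. Run the test of Lemma~\ref{lem:dense} on every router $X$. Let $Y$ be the graph on $V(H)$ formed by $P$ and all the graphs $B_X$, with each group replaced by its first vertex. Embed $Y$ in $H$, giving each edge of $P$ itself as a route $\ell$ times, and routing each edge of $B_X$ through $X$. Every edge of $Y$ has $\ell$ routes, and by \eqref{eq:basic}, $\Zcal(Y)$ can be certified at cost $O(\ell)$. By Lemma~\ref{lem:embed}, all these tests together cost $\Oh(\Delta\ell)\le\ell^{36}$ on $P$ and $\Oh(1)$ elsewhere.

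They certify the images of $\Zcal(Y)$, hence of every $\Zcal(B_X)$, and hence of every $\Zcal(X)$. Let $e$ be an edge of a router $X$, and let $R$ be the image in $X$ of a path of $B_X$ between the ends of $e$. Then $\cl e$ is the image of the cycle $e+R$ of $X$, plus the closure of the image of $R$. The latter is the image of a cycle of $Y$. So all closures are certified.
\end{proof}

\begin{lemma}\label{lem:high}
Suppose that any two vertices of $U\subseteq V(H)$ are joined by $\ell^{48}$ edge-disjoint paths in $H$. Then the cycles of $H[U]$ can be certified in $H$ at cost $\Oh(1)$.
\end{lemma}
\begin{proof}
It suffices to embed a Hamiltonian path $P$ on $U$ in $H$, with $b=\ell^{36}$ routes per edge and congestion $O(1)$. We then apply Lemma~\ref{lem:chords} to the union of $H[U]$ and $P$, followed by Lemma~\ref{lem:embed}.

Double every edge of $H$. In an Eulerian graph, the edges at any vertex can be split off in pairs without changing the edge connectivity between any two other vertices \cite{Lov76}. Doing so at all vertices outside $U$ gives a $2\ell^{48}$-edge-connected graph on $U$, embedded in $H$ with congestion $2$. A $2k$-edge-connected graph has $k$ edge-disjoint spanning trees \cite{NW61,Tut61}, so we get $\ell^{48}$ of them.

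Initially all of $U$ is \emph{active}. While there are $k\ge2$ active vertices, take $r=\ell^{46}$ unused trees, and embed in each a cycle through the active vertices, with congestion $2$. These cycles form a loopless $2r$-regular graph. By Lemma~\ref{lem:router}(a), it contains disjoint routers of minimum degree at least $r/4$ that cover half of its edges, and hence at least $k/2$ vertices. List the vertices of each router in any order. Since $2b\le(r/4)/\ell^9$, Lemma~\ref{lem:router}(b) joins each consecutive pair by $b$ routes, all edge-disjoint. Deactivate all but one vertex of each router.

At most $3k/4$ vertices stay active. So there are $O(\ell)$ rounds, and the trees do not run out. The joined pairs form a spanning tree of $U$, embedded with $b$ routes per edge and congestion $O(1)$. Traversing this tree in preorder gives $P$.
\end{proof}

\subsection{Simulating Vertices by Hypercubes}\label{sec:hubs}

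Let $q=\ell^{49}$, a power of two. A \emph{cube} is a copy of the hypercube with $q$ nodes. Recall that hypercubes of all dimensions have expansion $1$.

\begin{lemma}\label{lem:cube}
Let $H^+$ contain vertex-disjoint cubes, and let each of their nodes be incident to $\Oh(1)$ non-cube edges. Let $H^*$ be obtained by contracting the cube edges, and let $\Acal$ be a set of cycles of $H^+$ that use no cube edge. If $\Acal$ can be certified in $H^*$ at cost $\Oh(1)$, then the same holds in $H^+$.
\end{lemma}
\begin{proof}
Given $w$, add to the weight of each non-cube edge the total weight of the cubes it touches. This multiplies the total weight by at most $\ell^{O(1)}$. Take the test on $H^*$ for these weights. Non-cube edges keep their labels. The \emph{message} of a cube node is the list of labels of the non-cube edges at it. Pad the messages of each cube to a common length $y$. Then $y=\Oh(\|e\|_w)$ for every edge $e$ of that cube.

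For $1\le i\le\log q$, an \emph{$i$-face} is a subcube in which exactly the first $i$ coordinates vary. Encode the $2^i$ messages of each $i$-face by a Reed--Solomon code with one share for each edge of the face, so that any $\lceil2^i/4\rceil$ shares determine them all. A share has $O(y+\log q)$ bits. A cube edge stores the name of its cube, its position in the cube, and its at most $\log q$ shares. The cost is $\Oh(1)$.

Given $F$, call a node \emph{detached} if its component in its cube minus $F$ has at most $q/2$ nodes. The decoder knows which nodes are detached, and it can recover their messages. To see this, let $A$ be the component of a detached node $v$, and take the least $i\ge1$ such that $A$ fills at most half of the $i$-face containing $v$. By minimality, $A$ fills more than a quarter of this face. So more than $2^i/4$ edges of the face leave $A$, and they all belong to $F$.

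Let $F^*$ consist of the non-cube edges that are in $F$ or touch a detached node. The decoder computes $\Kcal_{F^*}$ in $H^*$. It outputs the space of all subsets of $F$ of the form $K^*+\delta_{H^+}(A)$, where $K^*\in\Kcal_{F^*}$ and $A$ is a set of detached nodes. Each such set is orthogonal to $\Acal$.

Now let $\delta(S)\subseteq F$ be a cut. The non-detached nodes of a cube form at most one component, so they lie on one side of $S$. Hence moving some set $A$ of detached nodes across the cut puts each cube entirely on one side. Then $\delta(S)+\delta(A)$ is a cut of $H^*$ inside $F^*$, so $\delta(S)$ is in the output.
\end{proof}

A \emph{hub} of $H$ is a connected subgraph with at most $\ell^{113}$ vertices in which a cube is embedded, injectively on nodes and with congestion at most $1+\log q$. One node of the cube, and its image, is called the \emph{root}.

\begin{lemma}\label{lem:hubs}
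Let $H$ be a local expander with at least $2M$ vertices, maximum degree $d=\Oh(1)$, and a Hamiltonian path. Define $U$ as in Lemma~\ref{lem:sparsify} with $\Lambda=\ell^{115}$. Then there are vertex-disjoint hubs, one for each $u\in U$, and paths of total congestion at most $2$ that join each $u$ to the root of its hub.
\end{lemma}
\begin{proof}
We first show that $H[X]$ contains a hub if $|X|>M$ and $H[X]$ has expansion $\ell^{-5}$. Let $a=\ell^{63}$. From a rooted spanning tree of $H[X]$, repeatedly cut off a lowest subtree with at least $a$ vertices. This gives $q$ disjoint trees with between $a$ and $da$ vertices, whose top vertices will be the images of the cube nodes.

For each cube edge in turn, we join the two corresponding trees by a path of length at most $\ell^7$ that avoids the edges of the earlier paths. There are at most $\ell^{57}$ such edges. So a set $A\subseteq X$ with $a\le|A|\le|X|/2$ has at least $\ell^{-5}|A|/2$ available leaving edges in $H[X]$. Balls around the two trees therefore grow by a factor $1+\ell^{-5}/(2d)$ per step until they exceed $|X|/2$, and they meet within $O(d\ell^6)$ steps. Extend each path inside its two trees to their top vertices. The trees and paths form a hub, since they have at most $qda+\ell^{57}\le\ell^{113}$ vertices.

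Now let any family of disjoint hubs be given, initially empty. Try to send one unit of flow from each vertex of $U$ to the roots, with capacity $2$ on each edge and at most one unit absorbed by each root. If this is possible, an integral flow gives the paths, and we discard the unused hubs. Otherwise we find a new hub disjoint from the others, as follows.

A minimum cut gives a set $A$ such that $p=|U\cap A|$ exceeds $2|\delta(A)|$ plus the number of roots in $A$. Fewer than $p/2$ segments contain an edge of $\delta(A)$, so $|A|\ge p\Lambda/2$. A hub that meets $A$ has its root in $A$ or an edge in $\delta(A)$, so fewer than $p$ hubs meet $A$. Remove their vertices from $A$ to get $A'$. Then
\[
|A'|\ge p\Lambda/4\qquad\text{and}\qquad|\delta(A')|\le2dp\,\ell^{113}\le|A'|/\ell .
\]
Split $A'$ recursively, along cuts with at most $\ell^{-2}$ edges per vertex of the smaller side, until every piece induces a graph of expansion $\ell^{-5}$. This cuts at most $\ell^{-2}|A'|\log|A'|=O(|A'|/\ell)$ edges. Some piece $X$ therefore has $|\delta_H(X)|=O(|X|/\ell)<\phi|X|$. Local expansion forces $|X|>M$, so $H[X]$ contains the new hub.
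\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}\label{sec:finish}

If $H$ has fewer than $2M$ vertices, use \eqref{eq:basic}. Otherwise, add a Hamiltonian path, routed with congestion $2$ along a spanning tree. By Lemma~\ref{lem:embed} it suffices to treat this larger local expander, which we again call $H$. Apply Lemma~\ref{lem:sparsify} with $\Lambda=\ell^{115}$, so that $\Lambda^3=M$. It remains to certify $\pi\Zcal(B)$.

Take the hubs and paths of Lemma~\ref{lem:hubs}. Build a graph $H^+$, embedded in $H$, from the following parts.
\begin{itemize}
\item A copy of $H$, embedded identically.
\item For each $u\in U$, a cube on new vertices, embedded in the hub of $u$.
\item For each cube node, a \emph{stub} edge to its image in the copy of $H$, with an empty route.
\item For each edge $uv$ of $B$, an edge between the roots of the cubes of $u$ and $v$. Its route is the sum of $\pi(uv)$ and the paths from $u$ and $v$ to their roots.
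\end{itemize}
The congestion is $\Oh(1)$. The last part is a copy of $B$. Its cycles map onto $\pi\Zcal(B)$, because the paths to the roots cancel.

Contract the cubes to obtain $H^*$, and consider a cut that separates two contracted cubes. Either it contains $q/2$ stubs, or each of its sides contains at least $q/2$ vertices of the copy of $H$. By local expansion, it has at least $\phi q/2\ge\ell^{48}$ edges in both cases. So Lemma~\ref{lem:high} certifies the cycles of the copy of $B$ in $H^*$ at cost $\Oh(1)$. Lemma~\ref{lem:cube} certifies them in $H^+$, and Lemma~\ref{lem:embed} certifies $\pi\Zcal(B)$ in $H$. \qed

\section{Algorithmic Preprocessing}\label{sec:algo}

We now prove the second part of Theorem~\ref{thm:main}. Names, codes, constant-degree expanders, flows, splitting-off and tree packings are computable in polynomial time, and Theorems~\ref{thm:basis}, \ref{thm:ks} and~\ref{thm:krv} are algorithmic. The sparse cuts in Lemmas~\ref{lem:router}(a) and~\ref{lem:hubs} are found by Cheeger's sweep, and their thresholds allow for its quadratic loss. Lemma~\ref{lem:router}(b) is implemented by resampling two pairs whose walks collide. Two steps remain.

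\paragraph{The Decomposition.} We do not search for the moves of Lemma~\ref{lem:decomp}. We try to carry out the construction with the current partition, and extract a move if it fails. A disconnected part gives a split, and so does a minimum cut for an infeasible flow in the cut-matching game. Otherwise we obtain $H$ and follow the proof of Theorem~\ref{thm:local}. It uses the local expansion of $H$ in only three places.
\begin{itemize}
\item Inequality \eqref{eq:point} says that certain explicit quadratic forms are positive semidefinite. If one is not, linear algebra finds a violating $g$, and a level set of $|g|$ violates local expansion.
\item If the piece $X$ in Lemma~\ref{lem:hubs} has at most $M$ vertices, it violates local expansion.
\item If a minimum cut between two contracted cubes has fewer than $\ell^{48}$ edges, its restriction to the copy of $H$ violates local expansion.
\end{itemize}
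The last paragraph of the proof of Lemma~\ref{lem:decomp} turns a violating set into a merge. After each move we start the cluster again from the new partition. The potential starts at $O(n^2)$ and drops by $\Omega(1/\log M)$ per move, so there are polynomially many attempts.

\paragraph{The Walks.} In Claim~\ref{cl:choose}, the chosen set is the support of a Poisson process with intensity $\mu$. The total intensity is polynomial, so we can sample the set by running a Poisson number of random walks of each length. To resample an event, we draw a fresh set and copy its decisions on the variables of that event.

Following Haeupler, Saha, and Srinivasan \cite{HSS11}, we look only for small events. Let $k_0=\lceil c\log n/\log\Lambda\rceil$ for a large constant $c$. If a Type II event holds, we resample it. Otherwise each edge shares a chosen candidate with at most $\eta\Lambda\le\Lambda^2$ other edges. So there are $|E(J)|\cdot\Lambda^{O(k_0)}=\poly(n)$ linked patterns with at most $k_0$ edges, and we enumerate them. If one has no chosen witness, we resample a corresponding Type I event. If there is none, we stop.

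This is an initial part of a run of the algorithm in Theorem~\ref{thm:lll}. By \eqref{eq:lll}, it makes at most $|E(J)|$ resamplings in expectation. Its output violates Claim~\ref{cl:choose} only if the complete run goes on to resample an event whose pattern has more than $k_0$ edges. By \eqref{eq:typeI}, this has probability at most $2|E(J)|\sum_{k>k_0}\Lambda^{-2k}\le|E(J)|\cdot n^{-2c}$. The claim is used $n^{O(1)}$ times, so for large $c$ all uses succeed with probability at least $1-n^{-10}$. In that case the labels are correct for every query. This completes the proof of Theorem~\ref{thm:main}.

\section*{AI Disclosure}

The results and the text of this paper were produced by Claude, an AI model. The proofs have not been independently verified.

\end{document}
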